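\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\fq}{\mathfrak q}
\newcommand{\pH}{{}^p\mathcal H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\FM}{FM}

\begin{document}
\title{A Torelli theorem for irregular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of maximal Albanese dimension. We show that a continuous map $Y\to X$ of nonzero degree from a smooth projective variety yields a dominant rational map, provided it respects the Hodge filtrations of the completed Alexander modules. This gives a global Torelli theorem for all such $X$, which we extend to varieties of general type with Albanese fibers of dimension one.
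\end{abstract}
\maketitle

\section{Introduction}

The global Torelli problem asks:
\begin{problem}\label{P}
Let $h:Y\to X$ be a homotopy equivalence of smooth complex projective varieties which respects Hodge structures. Are $X$ and $Y$ birational?
\end{problem}
The answer depends on the varieties and on the Hodge structures that are used. For example:
\begin{enumerate}
\item it is positive for abelian varieties and for curves, using $H^1$;
\item a version for pointed curves holds, using the mixed Hodge structure on $\pi_1$ (cf. \cite{Hain87} and \cite{Pulte88});
\item it is negative for surfaces of general type if only $H^*(X,\Z)$ is used (cf. \cite{Todorov80}); and
\item an arithmetic analogue holds for subvarieties of products of hyperbolic curves (cf. \cite{SS16}).
\end{enumerate}

On an irregular variety one can twist cohomology by local systems from the Albanese variety, and assemble the results by the Fourier--Mukai transform. Chen and Hacon \cite{CH11} used this transform to study the Kodaira dimension. Iitaka's inequality over bases of maximal Albanese dimension is now well understood (see also \cite{CP17} and \cite{HPS18}), and a proof over arbitrary bases is given in the preprint \cite{OpenAI26}. Our aim is to recover from twisted cohomology the whole birational type of the variety.

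Let $a:X\to A$ be a morphism from a smooth projective variety to an abelian variety $A=V/\Gamma$, and put $\tilde X=X\times_AV$. A character $\rho:\Gamma\to\C^*$ of finite order defines a maximal ideal $\mathfrak m_\rho\subset\C[\Gamma]$. For $k\geq1$, the cohomology with local coefficients
$$H^j(X,\rho,k):=H^j\big(X,\C[\Gamma]/\mathfrak m_\rho^k\big)$$
has a Hodge filtration, which is written down in \S\ref{s-hodge}. For $k=1$ these groups make up the cohomology of the finite \'etale covers pulled back from $A$. Their limit over $k$ is the completion at $\rho$ of the Alexander module $H^j_c(\tilde X,\C)$.

Let $b:Y\to A$ be a second such morphism. An {\bf $A$-map} $h:Y\to X$ is a continuous map together with a $\Gamma$-equivariant lift $\tilde Y\to\tilde X$. Such a lift exists exactly when $a\circ h$ is homotopic to $b$. We call an $A$-map {\bf Hodge} if all the maps $h^*:H^j(X,\rho,k)\to H^j(Y,\rho,k)$ respect the Hodge filtrations. Every morphism over $A$ is a Hodge $A$-map. The main result is a converse.

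\begin{theorem}\label{T-map}
Assume that $a$ is generically finite onto its image and that $\dim b(Y)\geq\dim X>0$. If there is a Hodge $A$-map $h:Y\to X$, then there is a dominant rational map $f:Y\dashrightarrow X$ with $a\circ f=b$. If $\dim Y=\dim X$, then $\deg f=\deg h$.
\end{theorem}

Nothing is assumed about the degree of $a$, its image, or $\chi(X,\omega_X)$. When $a$ is finite, $f$ is a morphism by Zariski's main theorem, so the criterion is both necessary and sufficient.

When $a$ has fibers of positive dimension, Problem \ref{P} is reduced to a Torelli problem for the generic fiber:

\begin{theorem}\label{T-fib}
Let $h:Y\to X$ be a Hodge $A$-map which is a homotopy equivalence. Then $a(X)=b(Y)$. Over a dense open subset of this variety there are isomorphisms of variations of integral Hodge structure
$$R^ia_*\Z/{\rm tors}\cong R^ib_*\Z/{\rm tors}\qquad(i\geq0),$$
which multiply the Poincar\'e pairing of the fibers by $\deg h=\pm1$.
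\end{theorem}

\begin{corollary}\label{C-tor}
Let $a$ be the Albanese morphism of $X$. Assume either that $X$ is of maximal Albanese dimension, or that $X$ is of general type and $\dim a(X)=\dim X-1$. If a Hodge $A$-map $Y\to X$ is a homotopy equivalence, then $X$ and $Y$ are birational.
\end{corollary}
\begin{proof}
The first case follows from Theorem \ref{T-map}. In the second case the general fiber of $a$ is a disjoint union of curves of genus at least $2$. Apply Theorem \ref{T-fib} with $i=1$. The sign is positive by Riemann's bilinear relations, so the two families of principally polarized Jacobians are isomorphic. The indecomposable factors of these Jacobians correspond to the components of the fibers. Hence the Stein factorizations of $a$ and $b$ have the same function field, and over this field the two generic curves have isomorphic polarized Jacobians. By \cite[\S12]{Milne86} the curves are isomorphic over that field.
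\end{proof}

In particular the corollary covers every irregular surface of general type. Pure Hodge structures do not suffice: Example \ref{ex} shows that the corollary fails if the Hodge condition is imposed only for $k=1$. The results are not effective. For given $a$ and $b$ our arguments use only finitely many $\rho$, but they give no bound on $k$. We also obtain no new case of Iitaka's conjecture or of its variants.

The proof has two parts. First we show that the Hodge condition makes $h^*$ algebraic on the moduli space of line bundles with connection, so that $h^*$ comes from morphisms of complex perverse sheaves on $A$. This rests on the work of Laumon \cite{Laumon96}, Rothstein \cite{Rothstein96} and Schnell \cite{Schnell15}. However, a permutation representation over $\C$ does not determine a covering. We therefore show that these morphisms are integral, and then recover the sheets of $a$ from a lattice. This needs the sharp codimension bound of generic vanishing with coefficients in $\mathbb F_p$. In characteristic zero the bound is proved in \cite{Schnell15} and \cite{BSS18}; we derive it over any field by circle valued Morse theory, in the manner of Novikov \cite{Novikov81}. The Mellin transform used below goes back to Gabber and Loeser \cite{GL96} (see also \cite{LMW21}). For mixed Hodge structures on Alexander modules see \cite{EH24}.

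\section{Preliminaries}

\subsection{Notation}\label{s-not}
Varieties are irreducible and defined over $\C$, and $g=\dim A$. Sheaves are taken in the classical topology. Complexes are bounded and algebraically constructible, with coefficients in a ring $R$ which is $\Z$ or a field. We write $\pH^j$ for perverse cohomology \cite{BBD82}.

Let $P$ be a perverse sheaf on $A$ over any field. We use two standard facts.

(a) Let $z$ be a holomorphic function near $x\in A$ with $z(x)=0$. The points at which $dz$ lies in the singular support of $P$ form an analytic set, on which $z$ is locally constant. Near $x$, the restriction of $R\Gamma_{\{{\rm Re}\,z\leq0\}}P$ to $\{{\rm Re}\,z=0\}$ is supported in this set. It is the complex of vanishing cycles, and it is perverse (cf. \cite[Chapters VIII and X]{KS90} and \cite{Schurmann03}).

(b) The characteristic cycle $\sum m_W[T_W^*A]$ of $P$ is effective, and $\chi(A,P)=\sum m_Wd_W$. Here $d_W\geq0$ is the degree of the Gauss map $T_W^*A\to H^0(A,\Omega^1_A)$ (cf. \cite{FK00}).

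Note that $d_W>0$ if $W$ has finite stabilizer. Indeed, suppose that the fibers of the Gauss map have positive dimension. A form $\alpha$ vanishes on the image in $A$ of any component of the fiber over $\alpha$, hence on the abelian subvariety generated by the differences of its points. There are only countably many abelian subvarieties. So a single nonzero one is killed by every conormal vector of $W$, and it therefore stabilizes $W$.

\subsection{Hodge filtration}\label{s-hodge}
Put $\Lambda=R[\Gamma]$. Let $\mathcal L$ be the local system on $A$ whose sections are the locally constant $\Lambda$-valued functions $s$ on $V$ with $s(z+\gamma)=\gamma\, s(z)$. Choose linear coordinates $z_1,\dots,z_g$ on $V$. The substitution
$$\gamma\longmapsto\rho(\gamma)\exp\Big(\sum u_iz_i(\gamma)+\sum w_i\overline{z_i(\gamma)}\Big)$$
identifies $\C[\Gamma]/\mathfrak m_\rho^k$ with $\C[u,w]/(u,w)^k$. Then $H^*(X,\rho,k)$ is the cohomology of
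$$E_k=E^\bullet(X,\C_\rho)\otimes\C[u,w]/(u,w)^k,\qquad D=d+\sum a^*(u_i\,dz_i+w_i\,d\bar z_i)\wedge\,,$$
where $E^\bullet$ denotes smooth forms.

Let $F^pE_k$ be spanned by the elements $\eta\, u^\mu w^\nu$ with $\eta$ of type $(r,s)$ and $r-|\mu|\geq p$. This is a subcomplex, and the images of the $H^j(F^pE_k)$ form the {\bf Hodge filtration} of $H^j(X,\rho,k)$. It is the usual filtration attached to the canonical unipotent variation of \cite{HZ87}, twisted by $\rho$. We put
$$\hat H^j(X,\rho)=\varprojlim_kH^j(X,\rho,k),\qquad F^p\hat H^j(X,\rho)=\varprojlim_kF^pH^j(X,\rho,k).$$

\subsection{Fourier--Mukai transform}\label{s-FM}
The {\bf Mellin transform} of a complex $K$ on $A$ is
$$MK=R\Gamma(A,K\otimes\mathcal L).$$
It is a perfect complex of $\Lambda$-modules, and morphisms between such complexes are taken in the derived category. If $\chi:\Lambda\to F$ is a homomorphism to a field, then $MK\otimes^L_\Lambda F=R\Gamma(A,K\otimes^LF_\chi)$. An $A$-map $Y\to X$ induces a morphism $M(Ra_*\Z)\to M(Rb_*\Z)$.

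Now let $R=\C$ and $\Char(A)={\rm Spec}\,\C[\Gamma]$. Let $A^\natural$ be the moduli space of line bundles with integrable connection on $A$. It is an affine bundle $q:A^\natural\to\hat A={\rm Pic}^0(A)$. Monodromy identifies $A^\natural$ with $\Char(A)$ as a complex manifold, though not as a variety. We need the following results.

(c) If $S$ is a simple perverse sheaf of geometric origin, then every irreducible component of $\{\chi\mid H^i(A,S\otimes\C_\chi)\neq0\}$ is of the form $\rho\cdot\pi^*\Char(B)$. Here $\rho$ has finite order and $\pi:A\to B$ is a quotient with connected fibers (cf. \cite{Schnell15}). Such a set is also algebraic in $A^\natural$.

(d) The Fourier--Mukai transform $\FM:D^b_{\rm coh}(\mathcal D_A)\to D^b_{\rm coh}(\cO_{A^\natural})$ is an equivalence (cf. \cite{Laumon96} and \cite{Rothstein96}). By the Riemann--Hilbert correspondence we regard $\FM$ as a fully faithful functor on constructible complexes. There is a functorial isomorphism $\FM(K)^{\rm an}\cong(MK)^{\rm an}$ (cf. \cite{Schnell15}).

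The next lemma says that the Hodge filtration records the algebraic structure of $A^\natural$. Near $\rho$, the $w_i$ are analytic coordinates on $\hat A$ and the $u_i$ are affine coordinates on the fibers of $q$. The completion at $\rho$ of the coherent sheaf $\mathcal H=\mathcal H^j\FM(Ra_*\C)$ is $\hat H^j(X,\rho)$.

\begin{lemma}\label{l-alg}
Let $W\subset\hat A$ be an affine neighborhood of $q(\rho)$.
\begin{enumerate}
\item The expansion at $\rho$ of an algebraic section of $\mathcal H$ over $q^{-1}W$ lies in $F^p\hat H^j(X,\rho)$ for some $p$.
\item Every element of $F^p\hat H^j(X,\rho)$ is a finite $\C[[w]]$-linear combination of such expansions.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the pull-back to $X\times\hat A$ of the normalized Poincar\'e bundle. Then $\FM(Ra_*\C)$ is the direct image of the relative de Rham complex of $\mathcal P$, with its universal connection, on $X\times A^\natural$.

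Let $\mathcal A_e\subset q_*\cO_{A^\natural}$ be the vector bundle of functions of degree at most $e$ on the fibers. The push-forward of the de Rham complex to $X\times\hat A$ is the union of the subcomplexes $\mathcal K^p$ with terms $\Omega_X^r\otimes\mathcal P\otimes\mathcal A_{r-p}$. Their terms are coherent and their differentials are $\cO_{\hat A}$-linear. So their $j$-th direct images $\mathcal G^p$ are coherent sheaves on $\hat A$, with direct limit $q_*\mathcal H$.

Near $q(\rho)$, the holomorphic structure of $\mathcal P$ is $\bar\partial+\sum w_i\,d\bar z_i$ and its connection is $\partial+\sum u_i\,dz_i$. By GAGA, the theorem on formal functions and the Dolbeault resolution, the completion of $\mathcal G^p$ at $q(\rho)$ is $H^j(\varprojlim F^pE_k)$. The transition maps of the complexes $F^pE_k$ are surjective, and their cohomology is finite dimensional. By the Mittag-Leffler condition, this completion equals $\varprojlim H^j(F^pE_k)$ and has image $F^p\hat H^j(X,\rho)$. Both claims follow.
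\end{proof}

\section{Perverse sheaves with integer coefficients}

\subsection{Generic vanishing over any field}

\begin{theorem}\label{T-GV}
Let $P$ be a perverse sheaf on $A$ over a field $R$. Let $F$ be an extension field of $R$ and $\chi:\Gamma\to F^*$ a character. If $H^i(A,P\otimes F_\chi)\neq0$, then the transcendence degree $r$ of $R(\chi(\Gamma))$ over $R$ satisfies $r\leq2g-2|i|$.
\end{theorem}
\begin{proof}
We argue by induction on $g$. Since $|i|\leq g$, we may assume that $r>0$, and also that $F=R(\chi(\Gamma))$. Choose a transcendence basis of the form $x_j=\chi(\gamma_j)$, $1\leq j\leq r$. Extend the $x_1$-adic valuation of $R(x_1,\dots,x_r)$ to a discrete valuation $v$ of $F$, with valuation ring $O$ and residue field $\kappa$. The residues of $x_2,\dots,x_r$ are algebraically independent over $R$.

The homomorphism $v\circ\chi$ is a positive multiple of a surjection $\ell:\Gamma\to\Z$. Choose $\gamma_0$ with $\ell(\gamma_0)=1$ and put $t=\chi(\gamma_0)$. Then $v(t)>0$, and $\chi_0=\chi\, t^{-\ell}$ takes values in $O^*$. Let $\bar\chi_0$ be its reduction. Let $\sigma:A\to\mathbb R/\Z$ be the homomorphism inducing $\ell$. We have $d\sigma={\rm Re}\,\alpha$ for a nonzero holomorphic one-form $\alpha$.

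The complex $G=R\sigma_*(P\otimes O_{\chi_0})$ has finitely generated stalk cohomology. It is locally constant on the arcs $I_1,\dots,I_s$ between finitely many points $c_1,\dots,c_s$, where $s\geq1$. Twisting by $t^\ell$ amounts to twisting $G$ by a rank one local system on the circle. Hence $R\Gamma(A,P\otimes F_\chi)=C\otimes_OF$, where
$$C={\rm Cone}\Big(\bigoplus G_{c_j}\longrightarrow\bigoplus R\Gamma(I_j,G)\Big)[-1].$$
The arrow is the difference of the restriction maps to the two adjacent arcs, with one of these $2s$ maps multiplied by $t$. Since $H^i(C\otimes F)\neq0$, we have $H^i(C\otimes^L\kappa)\neq0$.

Over $\kappa$ the map multiplied by $t$ disappears, and the arrow becomes triangular. Say that the lost map is a restriction to the left; the other case is symmetric. Then $C\otimes^L\kappa$ is an iterated extension of the shifted cones of the restrictions to the right. By proper base change these are the complexes
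$$R\Gamma(A,\Phi_j\otimes\kappa_{\bar\chi_0}),\qquad \Phi_j=\big(R\Gamma_{\{\sigma\leq c_j\}}P\big)\big|_{\sigma=c_j},$$
where the inequality is read in a small arc around $c_j$.

By \S\ref{s-not}(a), $\Phi_j$ is perverse and is supported on a compact analytic set on which the primitives of $\alpha$ are locally constant. Its support therefore lies in finitely many cosets of the largest abelian subvariety $B$ on which $\alpha$ vanishes. Put $g'=\dim B<g$, and note that $\pi_1(B)\subset\ker\ell$.

One of the displayed complexes has nonzero $H^i$. By induction, $\bar\chi_0(\pi_1(B))$ generates a field of transcendence degree at most $2g'-2|i|$. The group $\ker\ell/\pi_1(B)$ has rank $2g-1-2g'$. Thus $\bar\chi_0(\ker\ell)$ generates a field of transcendence degree at most $2g-1-2|i|$. This field contains the residues of $x_2,\dots,x_r$, so $r\leq2g-2|i|$.
\end{proof}

\subsection{Faithfulness}
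Suppose that $R$ is a field and that $\fq\subset\Lambda$ is a prime of height $c$. By Theorem \ref{T-GV}, the minimal free complex representing $(MP)_\fq$ lies in degrees $[-c/2,c/2]$. We say that $\fq$ is {\bf extremal} for $P$ if $c$ is even and this complex is nonzero in degree $c/2$ or $-c/2$. The next lemma extends to our coefficients a consequence of Schnell's $t$-exactness theorem \cite{Schnell15}.

\begin{lemma}\label{l-neg}
Let $P$ and $Q$ be perverse sheaves over $R$. Then
$$\Hom(MP,MQ[i])=0\qquad\forall i<0.$$
If $R$ is a field, every associated prime of the $\Lambda$-module $\Hom(MP,MQ)$ is extremal for both $P$ and $Q$.
\end{lemma}
\begin{proof}
Put $C=R\Hom_\Lambda(MP,MQ)$ and let $\fq$ have height $c$. We claim that $C_\fq$ is represented by a free complex in degrees $\geq-c$. This follows from the bound above if $R$ is a field, or if $R=\Z$ and $\fq\cap\Z=0$.

Suppose that $R=\Z$ and that $\fq$ contains a prime number $p$. Its image in $\mathbb F_p[\Gamma]$ has height $c-1$. The complexes $P\otimes^L\mathbb F_p$ and $Q\otimes^L\mathbb F_p$ lie in perverse degrees $-1$ and $0$. So the minimal complexes of $MP$ and $MQ$ lie in degrees $[-(c+1)/2,(c-1)/2]$, which proves the claim.

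Since $\Lambda_\fq$ is regular of dimension $c$, the local cohomology of $C_\fq$ lies in degrees $\geq0$. If $H^i(C)$ is the lowest nonzero cohomology module and $\fq$ is associated to it, then $H^i_\fq(C_\fq)\neq0$. Hence $i\geq0$. If $i=0$, the minimal complex of $C_\fq$ must reach degree $-c$. Over a field this makes $\fq$ extremal for $P$ and $Q$.
\end{proof}

Let $K$ and $K'$ be complexes. By Lemma \ref{l-neg} and \cite[1.1.9]{BBD82}, a morphism $\phi:MK\to MK'$ induces unique compatible morphisms on the transforms of the perverse truncations. It therefore induces morphisms
$$\phi^j:M(\pH^jK)\to M(\pH^jK').$$
This construction is additive, respects composition, and commutes with extension of scalars from $\Z$ to $\C$.

\begin{lemma}\label{l-cons}
If $MK=0$, then $K=0$.
\end{lemma}
\begin{proof}
After tensoring with $\Q$ and with each $\mathbb F_p$, we may assume that $R$ is a field. We use induction on $g$, the case $g=0$ being trivial. The construction above, applied to the identity of $MK$, gives $M(\pH^jK)=0$. So we may assume that $K$ is perverse.

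For a nonzero abelian subvariety $B$, the direct image of $K$ on $A/B$ has zero Mellin transform, and hence is zero. In particular $\chi(B+x,K)=0$ for all $x\in A$.

Suppose that the characteristic cycle of $K$ contains $T_W^*A$ with $W\neq A$. Let $B_0$ be the identity component of the stabilizer of $W$, and let $B\neq0$ be a complementary abelian subvariety. A general coset $B+x$ is transverse to a Whitney stratification adapted to $K$. So a shift of $K|_{B+x}$ is perverse, and its characteristic cycle contains the conormal varieties of the components of $W\cap(B+x)$. This intersection is the inverse image of $W/B_0$ under the isogeny $B+x\to A/B_0$. It is therefore nonempty, and its components have finite stabilizers. By \S\ref{s-not}(b) we get $\chi(B+x,K)\neq0$, a contradiction.

Thus $K$ is a shifted local system. Its stalk is the top cohomology module of $MK$, so $K=0$.
\end{proof}

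\begin{corollary}\label{c-int}
The functor $M$ is faithful on perverse sheaves. Moreover, let $\theta:P\to Q$ be a morphism of perverse sheaves over $\Z$. If $M\theta$ is divisible by an integer $m$ in $\Hom(MP,MQ)$, then $\theta(P)\subset mQ$.
\end{corollary}
\begin{proof}
Let $I$ be the image of a morphism $\theta:P\to Q$. By Lemma \ref{l-neg}, applied to the kernel and cokernel of $\theta$, both maps
$$\Hom(MI,MI)\to\Hom(MI,MQ)\to\Hom(MP,MQ)$$
are injective. Their composite sends the identity to $M\theta$. Hence $M\theta=0$ implies $MI=0$, and then $I=0$ by Lemma \ref{l-cons}.

For the second claim, $m$ annihilates $Q/mQ$. So the composite $P\to Q\to Q/mQ$ has zero transform, and it vanishes.
\end{proof}

\section{Proofs of Theorems \ref{T-map} and \ref{T-fib}}

The following is a form of Schnell's structure theorem for simple objects \cite{Schnell15}.

\begin{lemma}\label{l-simple}
Let $S$ be a simple complex perverse sheaf of geometric origin, and let $\fq$ be extremal for $S$, of height $2r$. Then the closure $T$ of $\fq$ has the form $\rho\cdot\pi^*\Char(B)$ of \S\ref{s-FM}(c). The complex $MS$ is the push-forward of a complex on $T$, and $(MS)_\fq$ has cohomology only in degree $r$.
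\end{lemma}
\begin{proof}
By Theorem \ref{T-GV}, $T$ is a component of the locus where $H^i(A,S\otimes\C_\chi)\neq0$, for $i=r$ or $i=-r$. So it has the stated form, and the fibers of $\pi$ have dimension $r$. Theorem \ref{T-GV} at the generic point of $\Char(B)$ gives $\pH^iR\pi_*(S\otimes\C_\rho)\neq0$.

By \cite[4.2.6]{BBD82}, $S\otimes\C_\rho$ has a nonzero subobject or quotient of the form $\pi^*N[r]$ with $N$ perverse. Being simple, it equals $\pi^*N[r]$. By the projection formula, $MS$ is the push-forward of $(MN)[-r]$ from $\Char(B)\cong T$. At the generic point, $MN$ is concentrated in degree $0$.
\end{proof}

From now on $h:Y\to X$ is a Hodge $A$-map. Put
$$P^j=\pH^j(Ra_*\Z_X),\qquad Q^j=\pH^j(Rb_*\Z_Y),$$
and let $\phi^j:MP^j\to MQ^j$ be induced by $\phi=h^*$.

We recall the decomposition theorem (cf. \cite{BBD82}, \cite{Saito88} and \cite{dCM05}). We have $Ra_*\Q\cong\bigoplus P^j_\Q[-j]$, where $P^j_\Q$ is semisimple and underlies a polarizable Hodge module of weight $j$. The graded pieces of the perverse filtration on $H^*(X,\C_\chi)$ are the groups $H^*(A,P^j\otimes\C_\chi)$. For $\chi$ of finite order, this identification respects Hodge structures. The same holds for $Y$.

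\begin{theorem}\label{T-key}
For each $j$ there are an integer $m>0$ and a morphism $\theta:P^j\to Q^j$ such that:
\begin{enumerate}
\item $M\theta=m\phi^j$;
\item $\theta(P^j)\subset mQ^j$; and
\item $\psi^j:=\theta/m:P^j_\Q\to Q^j_\Q$ is a morphism of Hodge modules.
\end{enumerate}
\end{theorem}
\begin{proof}
{\it Step 1: complex coefficients.} Decompose $Ra_*\C$ and $Rb_*\C$ into shifts of simple perverse sheaves. Let $S[-j]$ and $S'[-j]$ be summands of the first and the second, and let $\xi:MS\to MS'$ be the corresponding component of $\phi$. We show that $\xi$ comes from a morphism $S\to S'$.

We may assume that $\xi\neq0$. By Lemmas \ref{l-neg} and \ref{l-simple}, $MS$ and $MS'$ then have the same support $T=\rho\cdot\pi^*\Char(B)$, say of codimension $2r$. Moreover, the generic point of $T$ is the only associated prime of $\Hom(MS,MS')$.

We now regard $T$ as an algebraic subvariety of $A^\natural$. It is an affine bundle over the projective variety $q(T)$. Consider the algebraic coherent sheaves
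$$\mathcal F=\mathcal H^r\FM(S),\qquad\mathcal F'=\mathcal H^r\FM(S'),$$
$$\mathcal E=\mathcal H^0R\mathcal Hom(\FM(S),\FM(S')).$$
By \S\ref{s-FM}(d), the properties found above carry over to $A^\natural$. Thus $\mathcal F$ and $\mathcal F'$ are $\cO_T$-modules, and $\mathcal E$ is a torsion free $\cO_T$-module. The natural map $\mathcal E\to\mathcal Hom(\mathcal F,\mathcal F')$ is injective and generically bijective. Since the $R\mathcal Hom$ has no cohomology in negative degrees, full faithfulness of $\FM$ gives
$$\Hom(S,S')=H^0(A^\natural,\mathcal E).$$
Now $\xi$ is a holomorphic section of $\mathcal E$, and we must prove that it is algebraic.

Let $H$ be a sufficiently ample line bundle on $\hat A$. Since $q$ is affine, the sheaves $\mathcal F\otimes q^*H$ and $\mathcal Hom(\mathcal F',\cO_T)\otimes q^*H$ are generated by global algebraic sections. Choose such sections $s$ and $\lambda$. Then $\tau=\lambda(\xi(s))$ is a holomorphic section of $q^*H^2$ on $T$.

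Trivialize $H$ near $q(\rho)$ and expand at $\rho$. The sheaves $\mathcal F$ and $\mathcal F'$ are algebraic direct summands of $\mathcal H^{j+r}\FM(Ra_*\C)$ and $\mathcal H^{j+r}\FM(Rb_*\C)$. By Lemma \ref{l-alg}(1), the expansion $\hat s$ lies in some $F^p\hat H^{j+r}(X,\rho)$. As $h$ is Hodge, we have $h^*\hat s\in F^p\hat H^{j+r}(Y,\rho)$. By Lemma \ref{l-alg}(2), $h^*\hat s$ is a finite $\C[[w]]$-linear combination of expansions of algebraic sections. Projecting to $\mathcal F'$ and applying $\lambda$, we find that the Taylor series of $\tau$ at $\rho$ has finite degree, say at most $e$, in the fiber coordinates $u$.

The derivatives of $\tau$ of order $e+1$ along the fibers of $T\to q(T)$ thus vanish near $\rho$. Since $T$ is connected, they vanish everywhere. Therefore $\tau$ is a holomorphic section of an algebraic vector bundle on $q(T)$, namely $H^2$ tensored with the bundle of functions of degree at most $e$ on the fibers. By GAGA, $\tau$ is algebraic.

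This holds for all $s$ and $\lambda$, so $\xi$ agrees with a rational section of $\mathcal E$. Write that section locally as $\epsilon/\beta$, with $\epsilon$ in $\mathcal E$ and $\beta$ in $\cO_T$. Then $\epsilon=\beta\xi$ in the torsion free sheaf $\mathcal E^{\rm an}$, and faithful flatness gives $\epsilon\in\beta\mathcal E$. So $\xi$ is algebraic.

{\it Step 2: integer coefficients.} The map
$$M:\Hom(P^j,Q^j)\to\Hom(MP^j,MQ^j)$$
commutes with $\otimes_\Z\C$. By Step 1, the class of $\phi^j$ in its cokernel dies after tensoring with $\C$. This class is therefore torsion, which gives (1). Then (2) follows from Corollary \ref{c-int}.

By the construction of $\phi^j$, we also obtain the following. For every character $\chi$, the map $h^*:H^*(X,\C_\chi)\to H^*(Y,\C_\chi)$ respects the perverse filtrations, and its graded pieces are induced by the $\psi^j$.

{\it Step 3: Hodge type.} By the decomposition by strict support and the theorem of the fixed part, $\Hom(P^j_\Q,Q^j_\Q)$ has a Hodge structure of weight $0$ for which evaluation is a morphism of Hodge modules. Write $\psi^j=\sum\psi_{p,-p}$ accordingly.

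For $\chi$ of finite order, $\psi_{p,-p}$ acts on twisted cohomology with type $(p,-p)$. On the other hand, the Hodge condition for $k=1$ says that $h$ induces morphisms of Hodge structures on the finite covers pulled back from $A$. So $\psi^j$ acts with type $(0,0)$. Hence for $p\neq0$, $\psi_{p,-p}$ acts as zero for all $\chi$ of finite order.

By semisimplicity, the image of $\psi_{p,-p}$ is a direct summand of both source and target. It therefore has no twisted cohomology at characters of finite order. By \S\ref{s-FM}(c) it has none at any character, and by Lemma \ref{l-cons} it is zero. This proves (3).
\end{proof}

\begin{lemma}\label{l-dual}
Assume that $\dim X=\dim Y=n$, and let $\delta=\deg h$. Identify $P^{2n-j}_\Q$ and $Q^{2n-j}_\Q$ with the Verdier duals of $P^j_\Q$ and $Q^j_\Q$. Then
$$(\psi^{2n-j})^t\circ\psi^j=\delta\cdot{\rm id}.$$
\end{lemma}
\begin{proof}
For every character $\chi$, the map $h^*$ multiplies the cup product pairing of $H^*(X,\C_\chi)$ with $H^*(X,\C_{\chi^{-1}})$ by $\delta$. On the perverse graded pieces of degrees $j$ and $2n-j$, this pairing induces the Verdier pairing. So the difference of the two sides acts as zero on $H^*(A,P^j\otimes\C_\chi)$ for all $\chi$. As in Step 3, semisimplicity and Lemma \ref{l-cons} show that it is zero.
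\end{proof}

\begin{proof}[Proof of Theorem \ref{T-map}]
Put $n=\dim X$ and $Z=a(X)$. Assume first that $\dim Y=n$. For an ample class $L$ on $A$ we have
\begin{equation}\label{e-deg}
(b^*L)^n=\delta\,(a^*L)^n,
\end{equation}
and both intersection numbers are positive. Hence $\delta>0$. By Lemma \ref{l-dual}, $\psi^n$ is injective. Comparing supports gives $Z\subset b(Y)$, and so $Z=b(Y)$.

Let $U\subset Z$ be a smooth dense open set over which $a$ and $b$ are finite \'etale, of degrees $d$ and $d'$. By \eqref{e-deg} we have $d'=\delta d$. Over $U$ the perverse sheaves $P^n$ and $Q^n$ are shifts of the local systems $a_*\Z$ and $b_*\Z$. By Theorem \ref{T-key}(2), the stalk of $\psi^n$ at a point $o\in U$ is an {\it integer} matrix
$$\Psi=(\Psi_{yx}):\Z^{a^{-1}(o)}\to\Z^{b^{-1}(o)}.$$
It commutes with monodromy, and $\Psi^t\Psi=\delta\cdot{\rm id}$ by Lemma \ref{l-dual}.

Monodromy is transitive on $b^{-1}(o)$, because $Y$ is irreducible. Hence $\Psi\mathbf 1=c\,\mathbf 1$ for some $c$, where $\mathbf 1$ is the vector with all entries $1$. Taking norms gives $c^2d'=\delta d$, so $c=\pm1$. Replacing $\Psi$ by $-\Psi$ if necessary, we have $\Psi\mathbf 1=\mathbf 1$. For the basis vector $e_x$ we then get
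$$\sum_y\Psi_{yx}=\langle\Psi e_x,\Psi\mathbf 1\rangle=\delta=\langle\Psi e_x,\Psi e_x\rangle=\sum_y\Psi_{yx}^2.$$
Since the entries are integers, each of them is $0$ or $1$. Since $\Psi\mathbf 1=\mathbf 1$, each row contains exactly one entry $1$.

Thus $\Psi$ is pull-back along a monodromy equivariant map $b^{-1}(o)\to a^{-1}(o)$. This defines a morphism of finite \'etale covers $b^{-1}(U)\to a^{-1}(U)$ of degree $\delta$, which is the required $f$.

If $\dim Y>n$, let $Y_0\subset Y$ be a general complete intersection of very ample divisors, of dimension $n$. Then $\dim b(Y_0)=n$, and $h|_{Y_0}$ is a Hodge $A$-map. By the first case, $b(Y_0)=Z$. The subvarieties $Y_0$ sweep out a dense subset of $Y$, so $b(Y)=Z$.

Let $U\subset Z$ be a dense open set over which $a$ is finite \'etale. Again by the first case, the pull-back of this cover to $b^{-1}(U)$ has a section over $Y_0\cap b^{-1}(U)$. For general $Y_0$, the map $\pi_1(Y_0\cap b^{-1}(U))\to\pi_1(b^{-1}(U))$ is surjective by the Zariski--Lefschetz theorem. So the section extends over $b^{-1}(U)$ and defines $f$. It is dominant because $a\circ f=b$ has image of dimension $n$.
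\end{proof}

\begin{proof}[Proof of Theorem \ref{T-fib}]
Here $\dim X=\dim Y$ and $\delta=\pm1$. The morphism $\phi$ is invertible, and hence so is each $\phi^j$. By Lemma \ref{l-cons}, applied to the cone of $\psi^j$, each $\psi^j$ is an isomorphism. Comparing supports gives $a(X)=b(Y)=:Z$.

Let $U\subset Z$ be a smooth dense open set over which $a$ and $b$ are smooth. Over $U$, with $j=i+\dim Z$, the sheaves $P^j$ and $Q^j$ are shifts of $R^ia_*\Z$ and $R^ib_*\Z$. By Theorem \ref{T-key}, $\psi^j$ restricts to an isomorphism of variations of rational Hodge structure that maps $R^ia_*\Z/{\rm tors}$ into $R^ib_*\Z/{\rm tors}$. By Lemma \ref{l-dual} these maps multiply the Poincar\'e pairings of the fibers by $\delta$. Both pairings are perfect over $\Z$, so the maps of lattices are isomorphisms.
\end{proof}

\begin{example}\label{ex}
Let $\pi:C\to E$ be a double cover of an elliptic curve, branched at two points, with involution $\iota$. For $t\in E$ put
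$$X_t=\{(c_1,c_2,c_3)\in C^3\mid\pi(c_1)+\pi(c_2)-\pi(c_3)=t\}/(\iota,\iota,\iota).$$
We exclude the finitely many $t$ for which the set in braces contains a triple of ramification points. Then $X_t$ is a smooth surface, and
$$a_t=(\pi(c_1),\pi(c_2)):X_t\to A=E\times E$$
is a $(\Z/2)^2$-cover. Its branch divisor $D_t$ consists of two fibers of each of $p_1$, $p_2$ and $p_1+p_2$, where $p_1,p_2$ are the projections. Since $2K_{X_t}\sim a_t^*D_t$, the canonical bundle is ample.

Write $\pi_*\Q=\Q\oplus\varepsilon$. The nontrivial summands of $a_{t*}\Q$ are
$$p_1^*\varepsilon\otimes p_2^*\varepsilon,\qquad p_1^*\varepsilon\otimes(p_1+p_2-t)^*\varepsilon,\qquad p_2^*\varepsilon\otimes(p_1+p_2-t)^*\varepsilon.$$
By the K\"unneth formula they have no $H^1$, and the three intermediate double covers are ramified. So $a_t$ is the Albanese morphism.

As $t$ varies, the three intermediate double covers are merely translated, by $0$, $(0,t)$ and $(t,0)$ respectively. Hence the Hodge structure of every finite \'etale cover of $X_t$ pulled back from $A$ is locally constant in $t$. For $t'$ near $t$, parallel transport therefore gives a diffeomorphism $X_{t'}\to X_t$ which is an $A$-map and satisfies the Hodge condition for $k=1$ and all $\rho$.

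However, $X_t$ is birational to only finitely many $X_{t'}$. Indeed, a birational map is an isomorphism, and it induces an affine automorphism of $A$ taking $D_t$ to $D_{t'}$. The linear part permutes the three directions of the branch divisor, which leaves finitely many choices. The automorphism also sends one of the finitely many nodes of $D_t$ to a prescribed intersection point of a fiber of $p_1$ and a fiber of $p_2$ in $D_{t'}$, and these fibers do not depend on $t'$. So there are finitely many such automorphisms, and hence finitely many such $t'$.
\end{example}

\end{document}
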